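# Optimal Online Matching of Reusable Resources: Rolling-Window Constraints and Delayed Linear Decision Rules

Claude

*Autonomous unpublished manuscript*

**Problem definition:** A platform assigns arriving requests to compatible resources, each of which becomes available again after a fixed usage duration. Nothing is known about future requests. Without reusability, the optimal competitive ratio is $1-1/e\approx0.632$. With reusability, this ratio was known to be attainable only in the limit of large capacities, and the best guarantee for arbitrary capacities was $0.589$. **Methodology/results:** We describe the schedules of a resource by a totally unimodular rolling-window polytope and use weak duality to reduce the analysis to one inequality per window. We then construct a randomized policy that satisfies all of these inequalities at once. It ranks resources by a linear function of a private random score, with a coefficient that ignores everything observed during the last usage duration. For a common duration, the policy is $(1-1/e)$-competitive for all rewards and capacities, and no policy does better. **Managerial implications:** In the worst case, reusability costs nothing, even if every resource is unique. The optimal guarantee requires neither forecasts nor optimization software.

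## 1. Introduction

Many platforms lend their resources instead of selling them. A vehicle is booked for a day, a server is leased for an hour, and a worker takes a shift. Each request can be served only by some of the resources and must be assigned on arrival. A policy is commonly judged by its *competitive ratio*, the fraction of the hindsight-optimal reward that it secures in expectation on every request sequence.

If each resource can be used only once, the problem is well understood. The Ranking algorithm of Karp et al. (1990) attains the optimal ratio $1-1/e$, and Aggarwal et al. (2011) extend this result to resource-dependent rewards. Reusability breaks the analysis of these algorithms. A resource that is assigned later also returns later, and so an additional resource can leave a future request worse off.

Delong et al. (2024) study the basic reusable model, in which all assignments last the same deterministic time. They prove the first guarantees above $1/2$ for unit capacities, the better of which is $0.589$. This leaves open whether $1-1/e$ is attainable. The main result of this paper is that it is.

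Our model has a parallel in robust optimization. Lauinger et al. (2024) consider a battery that must withstand every disturbance obeying a budget on each rolling time window. They observe that such budgets define a totally unimodular polytope. A worst case over this set is therefore binary, can be evaluated through a linear decision rule, and can be dualized with one multiplier per window. The schedules of a reusable resource obey a budget of the same form. We make the following contributions.

- We express competitiveness as a *robust constraint* over the schedules of each resource. By transferring the argument of Lauinger et al. (2024), we show that this constraint splits without loss into one inequality per rolling window (Theorem 1).
- We introduce *delayed linear decision rules*. They make the priority of a resource exactly uniformly distributed at the end of every window, conditionally on the history before that window. This is the new ingredient of the paper.
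- We prove that the resulting policy attains the *optimal competitive ratio* $1-1/e$ for a common duration, arbitrary rewards and arbitrary capacities. The guarantee holds even against a fractional benchmark (Theorem 2).
- We extend the policy to *resource-dependent durations*. Resources with the shortest duration keep the factor $1-1/e$, and any other resource with capacity $\gamma$ obtains the factor $1-(1+1/\gamma)^{-\gamma}$ (Theorem 3).

This paper belongs to the literature on the online allocation of reusable resources. Gong et al. (2022) prove that a myopic policy is $1/2$-competitive, even for random durations. Feng et al. (2021), for deterministic durations, and Goyal et al. (2025), for random durations, obtain guarantees that tend to $1-1/e$ as the smallest capacity grows. Linear programs with window constraints and resource-by-resource certificates are standard tools in this literature.

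The closest work is that of Delong et al. (2024). Their $0.589$-competitive policy redraws all ranks periodically, and a usage window generally straddles two of its periods. They also obtain the ratio $0.505$ by adapting the correlated selection technique of Fahrbach et al. (2022). We know of no better guarantee for unit capacities. Our policy has no periods and treats all windows alike. Within a single window, we use the offers of Aggarwal et al. (2011) and the randomized primal-dual argument of Devanur et al. (2013).

The main result rests on three assumptions, all shared with Delong et al. (2024).

The first is that durations are deterministic and common to all resources, as for daily rentals or standard shifts. Remark 2 and Appendix A weaken this assumption but do not remove it.

The second is that rewards depend only on the resource. If they could vary freely with the request, no constant ratio would be attainable even for one resource.

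The third is that the request sequence does not react to the random choices of the policy. An adversary who observes these choices can hold every policy to the ratio $1/2$ with two resources and two requests.

Section 2 states the problem. Section 3 reduces it to rolling windows, Section 4 presents the policy, and Section 5 concludes. Appendix A treats resource-dependent durations, and Appendix B contains all proofs.

**Notation.** We write $[y]^+=\max\{y,0\}$ and $h(z)=1-e^{-z}$. We set $h^{-1}(y)=-\ln(1-y)$ for $0\le y<1$ and $h^{-1}(y)=\infty$ for $y\ge1$. Expectations are taken over the random draws of the policy.

## 2. Problem Description

Consider a finite set $\mathcal I$ of resources. Resource $i$ has a reward $w_i>0$, an integer capacity $\gamma_i\ge1$ and a usage duration $\Gamma_i>0$, all of which are known in advance.

Requests $t=1,\dots,T$ arrive at times $\tau_1\le\dots\le\tau_T$. On arrival, request $t$ reveals its set $\mathcal N_t\subseteq\mathcal I$ of compatible resources. The platform must then reject it or assign it irrevocably to some $i\in\mathcal N_t$ with spare capacity. An assignment earns $w_i$ and occupies one unit of the capacity of $i$ during $[\tau_t,\tau_t+\Gamma_i)$. The number $T$ of requests is unknown.

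Arrival times matter only through the *windows*

$$
\mathcal W_i(t)=\{a_i(t)+1,\dots,t\},\qquad a_i(t)=\big|\{r:\tau_r\le\tau_t-\Gamma_i\}\big|.
$$

Note that $a_i(t)<t$ and that $a_i$ is nondecreasing. The *load* $\ell_i(t)$ is the number of requests in $\mathcal W_i(t)\setminus\{t\}$ that were assigned to $i$. Resource $i$ is *available* at $t$ if $\ell_i(t)<\gamma_i$. Its feasible schedules are thus the binary points of the polytope

$$
\mathcal D_i=\Big\{\delta\in[0,1]^T:\ \sum_{r\in\mathcal W_i(t)}\delta_r\le\gamma_i\ \ \forall t,\quad \delta_t=0\text{ if }i\notin\mathcal N_t\Big\}.
$$

Apart from the compatibility restrictions, this is a rolling-window budget set of the kind studied by Lauinger et al. (2024).

Given target factors $\rho_i\in(0,1]$, we measure a policy against the linear program

$$
\begin{array}{cl}
\max & \displaystyle\sum_{i\in\mathcal I}\sum_{t=1}^T\rho_iw_ix_{it}\\[2mm]
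\text{s.t.} & x_i\in\mathcal D_i\quad\forall i,\qquad \displaystyle\sum_{i\in\mathcal I}x_{it}\le1\quad\forall t.
\end{array}\tag{P}
$$

For $\rho_i\equiv1$, problem (P) relaxes the assignment problem of a planner who knows all requests. We call its optimal value the *fractional hindsight optimum*. If a policy always earns at least the optimal value of (P) for $\rho_i\equiv\rho$ in expectation, then it is $\rho$-competitive.

## 3. Window Decomposition

A natural way to certify a policy is to attach a price $\alpha_t\ge0$ to each request. Every resource is then charged for the most profitable schedule that it could serve at these prices. The best certificate of this form solves the robust optimization problem

$$
\min_{\alpha\ge0}\ \sum_{t=1}^T\alpha_t+\sum_{i\in\mathcal I}\ \max_{\delta\in\mathcal D_i\cap\{0,1\}^T}\ \sum_{t=1}^T(\rho_iw_i-\alpha_t)\,\delta_t.\tag{R}
$$

The embedded maximization problems couple decisions over the whole horizon. In contrast, each constraint of the following linear program involves only one window.

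$$
\begin{array}{cl}
\displaystyle\min_{\alpha,\beta\ge0} & \displaystyle\sum_{t=1}^T\alpha_t+\sum_{i\in\mathcal I}\sum_{r=1}^T\gamma_i\beta_{ir}\\[2mm]
\text{s.t.} & \displaystyle\alpha_t+\sum_{r\in\mathcal W_i(t)}\beta_{ir}\ge\rho_iw_i\qquad\forall t,\ \forall i\in\mathcal N_t
\end{array}\tag{R$'$}
$$

**Theorem 1 (Lossless window decomposition).** *The problems (P), (R) and (R′) have the same optimal value.*

Our guarantees need only the weak duality between (P) and (R′). The rest of Theorem 1, which rests on total unimodularity, shows that nothing is lost by arguing one window at a time.

We will obtain a feasible point of (R′) from a policy that runs auctions. Every available compatible resource makes an offer, and request $t$ accepts the highest offer $o_t$. If there is none, then $o_t=0$. We set $b_{it}=(w_i-o_t)/\gamma_i$ if $i$ wins request $t$ and $b_{it}=0$ otherwise. The choice $\alpha_t=\mathbb E[o_t]$ and $\beta_{it}=\mathbb E[b_{it}]$ makes the objective value of (R′) equal to the expected reward. It therefore remains to establish the *window inequalities*

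$$
\mathbb E\Big[o_t+\sum_{r\in\mathcal W_i(t)}b_{ir}\Big]\ge\rho_iw_i\qquad\forall t,\ \forall i\in\mathcal N_t.\tag{1}
$$

For single-use resources, (1) holds with $\rho_i=1-1/e$ if each resource draws a uniform score $v_i$ and offers $w_ih(v_i)$ (Devanur et al. 2013). The most obvious adaptation to reusable resources fails this test.

**Example 1 (Risks of stale scores).** Suppose that a resource draws a new score whenever it is assigned. Consider three resources with unit rewards, unit capacities and a common duration. All requests are spaced more than one duration apart.

The first $n$ requests are compatible with resources 1 and 2. Afterwards, one of these two holds a fresh score, and the other holds the minimum of $n+1$ uniform scores. The final request is compatible with resources 1 and 3.

Consider the left side of (1) for resource 1 and the final request as $n$ grows. If resource 1 holds the stale score, then resource 3 wins with probability tending to one, and the left side tends to $\int_0^1h(z)\,\mathrm dz=1/e$. If it holds the fresh score, then the left side equals $1-\frac12\int_0^12ze^{-z}\,\mathrm dz=2/e$. The two cases are equally likely, and the limit $3/(2e)\approx0.552$ falls short of $1-1/e$. Auctions lost long ago thus depress a score without contributing to the current window. $\square$

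## 4. Delayed Linear Decision Rules

Throughout this section we impose the following assumption and write $a(t)$ for $a_i(t)$.

**Assumption 1.** All resources have the same duration $\Gamma$.

We split each resource $i$ into $\gamma_i$ *units* of capacity one, which inherit its reward and its compatible requests. Every unit $i$ holds a private *score* $v_i$ and a *ceiling* $c_i(t)$. The ceiling is the upper bound on the score that an observer could infer from the winners and winning offers of requests $1,\dots,t$.

> **Delayed Ranking.** Each unit draws $v_i$ independently and uniformly from $(0,1]$ and sets $c_i(0)=1$. Request $t$ is processed as follows.
>
> 1. Every available unit $i\in\mathcal N_t$ offers $w_ih(z_i(t))$, where
> $$z_i(t)=\frac{v_i}{c_i(a(t))}.\tag{2}$$
> 2. The highest offer $o_t$ wins, with ties broken by a fixed order. If there is no offer, the request is rejected.
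> 3. The winner $j$ draws a new independent uniform score and sets $c_j(t)=1$. Every other unit $i$ that made an offer sets
> $$c_i(t)=\min\big\{c_i(t-1),\ c_i(a(t))\,h^{-1}(o_t/w_i)\big\}.\tag{3}$$
> All remaining units set $c_i(t)=c_i(t-1)$.

A unit that is available at $t$ has won none of the requests $a(t)+1,\dots,t-1$. Hence $c_i(a(t))$ refers to the score that it currently holds. Ceilings do not increase between wins, and (3) preserves the bound $v_i\le c_i(t)$. It follows that $z_i(t)\in(0,1]$.

The *normalized score* (2) is a linear decision rule in $v_i$. Its coefficient depends only on requests that arrived at least $\Gamma$ time units ago.

**Theorem 2 (Optimal competitive ratio).** *Under Assumption 1, the expected reward of Delayed Ranking is at least $1-1/e$ times the fractional hindsight optimum on every instance. No online policy has a competitive ratio above $1-1/e$, even if all rewards equal one and all capacities equal any prescribed integer.*

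The second assertion is classical (Karp et al. 1990, Mehta et al. 2007). The first follows from three properties of the rule (2), which hold simultaneously for all windows.

First, the rule is *exact*. Given the outcomes of the first $a(t)$ auctions, the scores held at that moment are independent and uniform below their ceilings. Dividing by $c_i(a(t))$ thus restores the uniform distribution on $(0,1]$ and removes the bias seen in Example 1.

Second, the rule is *unresponsive within a window*. All coefficients used in the window ending at $t$ are fixed before that window starts, and no unit assigned in the window returns in it. Conditionally on the past, the window is an ordinary matching problem with fixed offers. In such a problem, an additional bidder cannot harm any request.

Third, the rule is *monotone*. The normalized score of a unit can only rise while the unit waits. A unit that wins before the end of a window therefore keeps at least as much of its reward as its final, uniformly distributed normalized score would have left it.

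**Remark 1 (Role of the delay).** Without the delay, that is, with $c_i(t-1)$ in place of $c_i(a(t))$, the normalized scores would be fresh uniform variables at every request. For equal rewards, the policy would then select an available compatible unit uniformly at random, which is only $1/2$-competitive (Karp et al. 1990). Without any normalization, we are back in Example 1. If all requests arrive within one duration, Delayed Ranking coincides with the algorithm of Aggarwal et al. (2011). $\square$

**Remark 2 (Time-varying durations).** The proofs use only that $a(t)<t$ is nondecreasing, is common to all units, and is known when request $t$ arrives. Theorem 2 thus remains valid if durations vary with the request but not with the resource, provided that a later request never ends before an earlier one. $\square$

**Remark 3 (Implementation).** Each unit stores its score, its delayed ceiling, and a queue of the ceiling changes made during the last $\Gamma$ time units. A request then takes an amortized constant number of real arithmetic operations and evaluations of $h$ and $h^{-1}$ per compatible unit. $\square$

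## 5. Conclusions

We have determined the optimal competitive ratio for the online matching of reusable resources with a common deterministic duration. It equals $1-1/e$ for every capacity, just as for single-use resources. Weak duality reduces the analysis to rolling windows, and a linear decision rule with a delay of one duration handles all windows at once.

For platform operators, the result means that large inventories of identical units are not needed to secure the optimal worst-case guarantee. It also suggests a simple priority rule. A resource that has been passed over should be compensated, but only once a full usage duration has elapsed.

Two cases remain open. For resource-dependent durations and small capacities, Theorem 3 does not reach $1-1/e$, because a resource with a short duration can leave and return within the window of another resource. Random durations that let one assignment overtake another pose the same difficulty.

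## Appendix A. Resource-Dependent Durations

We now drop Assumption 1. Let $\Gamma=\min_i\Gamma_i$, and let $a$ be the window function associated with $\Gamma$. Then $a_i(t)\le a(t)$ for all $i$ and $t$.

Resources with duration $\Gamma$ are split into units and behave as in Section 4. All other resources are kept whole, and we call them *pools*. A pool $i\in\mathcal N_t$ offers

$$
w_i\big(1-p_i(\ell_i(t))\big),\qquad\text{where}\quad p_i(\ell)=(1+1/\gamma_i)^{\ell-\gamma_i}.
$$

This offer is positive if and only if the pool is available, and an offer of zero counts as no offer. Pools and units compete in the same auctions, and the update (3) uses the winning offer regardless of who made it. The offers of the pools follow the balancing rules of Kalyanasundaram and Pruhs (2000) and Albers and Schubert (2021). Feng et al. (2021) apply such rules to reusable resources.

**Theorem 3 (Resource-dependent durations).** *On every instance, the expected reward of the extended policy is at least the optimal value of (P) with*

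$$
\rho_i=\begin{cases}1-1/e&\text{if }\Gamma_i=\Gamma,\\ 1-(1+1/\gamma_i)^{-\gamma_i}&\text{if }\Gamma_i>\Gamma.\end{cases}
$$

The policy is thus always $1/2$-competitive. Its guarantee tends to $1-1/e$ as the capacities of the pools grow, however small the other capacities may be.

## Appendix B. Proofs

**Proof of Theorem 1.** Each row of the window constraints defining $\mathcal D_i$ has consecutive ones, and so does each upper bound $\delta_t\le1$. A binary matrix with this property is totally unimodular, and a totally unimodular system with integer right-hand sides has integral vertices (Nemhauser and Wolsey 1999, Chapter III.1). Fixing coordinates to zero defines a face and preserves integrality.

The inner maxima in (R) may therefore be taken over $\mathcal D_i$. Problem (R) is then the Lagrangian dual of (P) with respect to the constraints $\sum_ix_{it}\le1$. As (P) is a feasible and bounded linear program, the two optimal values agree.

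Next, define the forward windows

$$
\mathcal V_i(r)=\{t:r\in\mathcal W_i(t)\}=\{t\ge r:a_i(t)<r\}.
$$

If $t$ is the largest element of $\mathcal V_i(r)$, then $\mathcal V_i(r)\subseteq\mathcal W_i(t)$. Conversely, $\mathcal W_i(t)\subseteq\mathcal V_i(a_i(t)+1)$ for every $t$, because $a_i$ is nondecreasing. For nonnegative $x$, the window constraints of (P) are thus equivalent to

$$
\sum_{t\in\mathcal V_i(r)}x_{it}\le\gamma_i\qquad\forall i,\ \forall r.
$$

The bounds $x_{it}\le1$ are implied by $\sum_ix_{it}\le1$ and may be dropped. The linear programming dual of the resulting form of (P) is (R′). $\square$

The remaining results concern the extended policy of Appendix A, which reduces to Delayed Ranking when there are no pools. A *bidder* is a unit or a pool. We write $v_i(s)$ for the score held by unit $i$ after request $s$. We let $\mathcal F_s$ be the $\sigma$-algebra generated by the winners and winning offers of requests $1,\dots,s$. All ceilings up to request $s$ are $\mathcal F_s$-measurable.

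**Proposition 1.** *For every $s\in\{0,\dots,T\}$, conditionally on $\mathcal F_s$, the scores $v_i(s)$ are independent, and $v_i(s)$ is uniform on $(0,c_i(s)]$.*

*Proof.* The claim holds for $s=0$. Assume that it holds for $t-1$, and condition on $\mathcal F_{t-1}$. This fixes the set $\mathcal A$ of units that make an offer to request $t$ and their divisors $c_i(a(t))$. It also fixes the highest offer $\bar o$ of a pool, which we take to be zero if there is none.

The offer $O_i$ of a unit $i\in\mathcal A$ is a positive, continuous and strictly increasing function of $v_i(t-1)$ alone. Ties involving a unit thus have probability zero. If nobody makes an offer, nothing is revealed and nothing changes. Otherwise, there are two cases.

- A pool wins, with $o_t=\bar o$. This is the event $\bigcap_{i\in\mathcal A}\{O_i<o_t\}$.
- A unit $j$ wins. Revealing $o_t=O_j$ is then equivalent to revealing $v_j(t-1)$. Given this score, and provided that $O_j>\bar o$, unit $j$ wins on the event $\bigcap_{i\in\mathcal A\setminus\{j\}}\{O_i<o_t\}$.

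In both cases, the conditional distribution of the non-winning scores is their previous product distribution restricted to a product event. The restriction on a losing unit $i\in\mathcal A$ reads

$$
v_i(t-1)<c_i(a(t))\,h^{-1}(o_t/w_i),
$$

and units outside $\mathcal A$ are unrestricted. These scores thus remain independent and are uniform below their updated ceilings. A winning unit replaces its score by an independent uniform draw and has ceiling one. This proves the claim for $t$. $\square$

The next lemma is the usual monotonicity property of Ranking, stated for offers that may vary over time.

**Lemma 1.** *Consider a sequence of auctions in which bidder $k$ offers $f_{k,r}(n_k)\ge0$ in auction $r$. Here $n_k$ is the number of earlier auctions won by $k$, and each $f_{k,r}$ is a fixed nonincreasing function. The highest positive offer wins, and ties are broken by a fixed order. Compare this full run with the reduced run in which some bidder $i$ is absent.*

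*(i) In every auction, the highest offer of the full run is at least that of the reduced run.*

*(ii) Before every auction up to and including the first one won by $i$, all other bidders have the same numbers of wins in both runs.*

*Proof.* Let $n_k$ and $n_k'$ count the wins of $k$ in the full and in the reduced run. We show by induction that $n_k\le n_k'$ for all $k\ne i$ before every auction.

Only the winner $k\neq i$ of the current auction in the full run could violate this inequality, and only if $n_k=n_k'$. In that case, $k$ makes the same positive offer in both runs. Every rival offers at most as much in the reduced run as in the full run. Hence $k$ also wins in the reduced run, and the inequality persists.

Assertion (i) follows because the functions $f_{k,r}$ are nonincreasing. Assertion (ii) holds because removing a losing bidder does not change the outcome of an auction. $\square$

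**Proposition 2.** *The window inequality (1) holds with $\rho_i=1-1/e$ for every request $t$ and every unit $i\in\mathcal N_t$.*

*Proof.* Set $s=a(t)$, so that $\mathcal W_i(t)=\{s+1,\dots,t\}$. Let $\mathcal G$ be generated by $\mathcal F_s$ and the scores $v_k(s)$ of all units $k\ne i$. By Proposition 1, the variable

$$
z=v_i(s)/c_i(s)
$$

is uniform on $(0,1]$ conditionally on $\mathcal G$.

In the first part of the proof, we show that the auctions $s+1,\dots,t$ have the form required by Lemma 1. Fix a request $r$ in this range and a bidder $k$. We have $a_k(r)\le a(r)\le s$. Thus, every request among $s+1,\dots,r-1$ that $k$ has won still counts toward its load at $r$.

Let $m_{k,r}$ be the number of requests among $a_k(r)+1,\dots,s$ won by $k$. This number is $\mathcal F_s$-measurable. If $k$ has won $n$ of the requests $s+1,\dots,r-1$, then its load at $r$ is $m_{k,r}+n$. Its offer is therefore $f_{k,r}(n)$, where $f_{k,r}=0$ if $k\notin\mathcal N_r$ and otherwise

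$$
f_{k,r}(n)=\begin{cases}
w_k\,\big[1-p_k(m_{k,r}+n)\big]^+&\text{if $k$ is a pool},\\[1mm]
w_k\,h\big(v_k(s)/c_k(a(r))\big)&\text{if $k$ is a unit and }m_{k,r}+n=0,\\[1mm]
0&\text{if $k$ is a unit and }m_{k,r}+n\ge1.
\end{cases}
$$

The second line is correct because a unit with load zero has not won since request $a(r)\le s$ and thus still holds the score $v_k(s)$. Each $f_{k,r}$ is nonincreasing in $n$. For $k\ne i$, it is also $\mathcal G$-measurable, because $c_k(a(r))$ is $\mathcal F_s$-measurable.

In the second part, we bound the offer received by request $t$. Run the auctions $s+1,\dots,t$ with these functions but without bidder $i$. Let $o^\star$ be the highest offer for request $t$ in this reduced run, with $o^\star=0$ if there is none. Then $o^\star$ is $\mathcal G$-measurable, and so is

$$
z^\star=\min\{1,\ h^{-1}(o^\star/w_i)\}.
$$

Lemma 1(i) gives

$$
o_t\ge o^\star\ge w_i\big(1-e^{-z^\star}\big).\tag{4}
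$$

In the third part, we bound the reward kept by unit $i$. Assume that $z>z^\star$, which implies $w_ih(z)>o^\star$. We claim that $i$ wins some request $r\in\mathcal W_i(t)$.

Suppose that it wins none of $s+1,\dots,t-1$. By Lemma 1(ii), the highest competing offer for request $t$ is then $o^\star$. As $a(t)=s$, unit $i$ is available at $t$ and offers $w_ih(z)>o^\star$. It thus wins request $t$, which proves the claim.

Unit $i$ is available at the request $r$ that it wins, and so it has won none of the requests $a(r)+1,\dots,s$. Its ceiling cannot have increased over this range, that is, $c_i(a(r))\ge c_i(s)$. Consequently,

$$
b_{ir}=w_i\exp\!\big(-v_i(s)/c_i(a(r))\big)\ge w_ie^{-z}.\tag{5}
$$

All other terms $b_{ir'}$ are nonnegative. Combining (4) and (5) with the conditional uniformity of $z$ yields

$$
\mathbb E\Big[o_t+\sum_{r\in\mathcal W_i(t)}b_{ir}\,\Big|\,\mathcal G\Big]\ \ge\ w_i\big(1-e^{-z^\star}\big)+w_i\int_{z^\star}^1e^{-y}\,\mathrm dy\ =\ w_i\,(1-1/e).
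$$

Taking expectations completes the proof. $\square$

**Proposition 3.** *The window inequality (1) holds with $\rho_i=1-(1+1/\gamma_i)^{-\gamma_i}$ for every request $t$ and every pool $i\in\mathcal N_t$.*

*Proof.* We prove the inequality for every realization. Suppose that $i$ wins the requests $r_0<\dots<r_{L-1}$ in $\mathcal W_i(t)$, where $0\le L\le\gamma_i$. Since $a_i(r_j)\le a_i(t)$, the load of $i$ at $r_j$ is at least $j$. Hence

$$
\sum_{r\in\mathcal W_i(t)}b_{ir}\ \ge\ \frac{w_i}{\gamma_i}\sum_{j=0}^{L-1}p_i(j)\ =\ w_i\big(p_i(L)-p_i(0)\big),
$$

where the equality uses $p_i(j+1)-p_i(j)=p_i(j)/\gamma_i$. Moreover, $\ell_i(t)\le L$, and $o_t$ is at least the offer of $i$. This gives $o_t\ge w_i(1-p_i(L))$. The two bounds add up to $w_i(1-p_i(0))=\rho_iw_i$. $\square$

**Proof of Theorem 3.** The policy assigns requests only to available bidders. Each of the $\gamma_i$ units of a split resource wins at most once per window, and so the assignment is feasible for the original resources.

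Consider the instance in which the units are regarded as separate resources. Set $\alpha_t=\mathbb E[o_t]$ and $\beta_{ir}=\mathbb E[b_{ir}]$. By Propositions 2 and 3, this point is feasible in (R′) for the stated factors. If bidder $j$ wins request $t$, then $o_t+\gamma_jb_{jt}=w_j$. The objective value of the point thus equals the expected reward. By Theorem 1, the expected reward is at least the optimal value of (P) for the split instance.

Finally, take any feasible solution of (P) for the original instance. Dividing $x_i$ equally among the units of each split resource yields a feasible solution for the split instance with the same objective value. The claim follows. $\square$

**Proof of Theorem 2.** The first assertion is the special case of Theorem 3 without pools.

For the second assertion, we recall the classical argument. Take $n$ resources with reward one and capacity $\gamma$, and draw a uniformly random permutation $\pi$ of them. Within a time span shorter than $\Gamma$, release $n$ batches of $\gamma$ requests each. Batch $j$ is compatible with the resources $\pi(j),\dots,\pi(n)$. The hindsight optimum is $n\gamma$.

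Condition on the random draws of an arbitrary policy and on $\pi(1),\dots,\pi(j-1)$. This fixes the assignments of batch $j$. For every $l\ge j$, the resource $\pi(l)$ remains uniform over the $n-j+1$ compatible resources. It therefore receives at most $\gamma/(n-j+1)$ requests of batch $j$ in expectation. As no capacity is released in time to be reused, the expected reward divided by $n\gamma$ is at most

$$
\frac1n\sum_{l=1}^n\min\Big\{1,\ \sum_{j=1}^l\frac1{n-j+1}\Big\}\ \xrightarrow[n\to\infty]{}\ \int_0^1\min\{1,-\ln(1-y)\}\,\mathrm dy=1-\frac1e.
$$

For each $n$, some fixed permutation gives the policy no more than this average. Its competitive ratio is thus at most $1-1/e$. $\square$
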